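# The Exact Rate in Kolmogorov's Uniform Limit Theorem for Sums of Independent Random Vectors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kolmogorov showed that a sum of $n$ independent identically distributed random variables is close to an infinitely divisible law, uniformly over all distributions of the summands. On the real line, Arak proved in 1981 that the worst error has order $n^{-2/3}$. For random vectors, the best general bound known to us is Presman's $n^{-1/3}$ of 1973. We prove that the exact order is $n^{-2/3}$ in every fixed dimension, both for distribution functions and over all convex sets. The same upper bound holds in total variation, with a dimension-free constant, whenever the sum has an atom of polynomial size. The proof splits the summand law into a small component that smooths and a large component that is replaced by moment matching.

**1. Introduction.** Let $X_1,\dots,X_n$ be independent random vectors in $\mathbb R^d$ with common law $F$, and let $F^n$ be the law of $S_n=X_1+\dots+X_n$. This paper concerns the order of

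$$
\Delta_d(n)=\sup_F\ \inf_D\ \sup_{x\in\mathbb R^d}\big|F^n((-\infty,x])-D((-\infty,x])\big|, \tag{1}
$$

where $F$ ranges over all probability laws and $D$ over all infinitely divisible laws on $\mathbb R^d$.

No moment, smoothness or nondegeneracy condition appears in (1), and $F$ may change with $n$. The problem therefore covers Gaussian, Poisson and stable behavior, together with every combination of them at different scales and in different directions. Normal approximation over convex sets (Bentkus, 2003; Ling, 2026; Zhilova, 2026) needs moment conditions, and its error is in general no smaller than a constant times $n^{-1/2}$.

Kolmogorov (1956) proved that $\Delta_1(n)=O(n^{-1/5})$. The exponent was improved to $1/3$ by Kolmogorov (1963), and Le Cam (1965) attained this rate with suitably centered accompanying compound Poisson laws. Arak (1981) solved the problem on the line: for absolute constants $c,C>0$ and all $n$,

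$$
c\,n^{-2/3}\le \Delta_1(n)\le C\,n^{-2/3}. \tag{2}
$$

Arak and Zaitsev (1988) and Čekanavičius and Novak (2022) give the history.

In higher dimensions, Presman (1973) proved that $\Delta_d(n)\le C_d\,n^{-1/3}$. Faster rates are known for symmetric laws, on orthants (Zaitsev, 1988), on polyhedra with a bounded number of faces (Götze and Zaitsev, 2018), and in total variation for certain lattice laws (Čekanavičius and Jokubauskienė, 2026). As far as we know, Presman's exponent has not been improved for unrestricted $F$ in any dimension $d\ge2$. We also know of no earlier proof that the analogue of (1) for all convex sets tends to zero.

We show that $\Delta_d(n)\asymp n^{-2/3}$ for every $d$, and that the order is unchanged when orthants are replaced by all convex sets. The lower bound is Arak's. The upper bound is proved without using (2) or Arak's method of triangular functions.

One step of the approach, a third moment match, draws on the work of Deng and Zhang (2020) on the bootstrap for maxima. They compare two sums whose first three moments agree in aggregate, although individual summands need not be matched. Our proof also resembles theirs in using a mixture in which one component smooths while the other is tuned to match moments. Their smoothing component is Gaussian. An arbitrary $F$ has no such component, and adding one would destroy its lattice structure. We instead extract a smoothing component of mass $n^{-0.7}$ from $F$ itself. In its presence, nearly all the rest of $F$ can be exchanged for a law with boundedly many atoms and the same low moments in suitable coordinates. This leaves a multinomial problem, which an aggregate match of three moments solves. Other borrowed tools are credited where they appear.

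Section 2 states the main theorems. Section 3 gives the comparison theorems, and Section 4 gives an anti-concentration inequality for convex boundaries. All proofs are in the Supplement that follows the references.

Products and powers of measures are convolutions. We write $\delta_x$ for a point mass, $\widetilde F$ for the law of $-X_1$, and $\|\mu\|$ for the total variation norm. For a finite nonnegative measure $\nu$, put

$$
\mathrm{CP}(\nu)=e^{-\nu(\mathbb R^d)}\sum_{k\ge0}\frac{\nu^k}{k!}.
$$

Let $\mathscr D$ be the class of laws $\delta_a\mathrm{CP}(\nu)$, all of which are infinitely divisible. Let $\rho_c(F,G)=\sup_K|F(K)-G(K)|$, where $K$ ranges over convex Borel sets. Subscripts on a constant list the quantities on which it depends, and its value may change from line to line.

**2. Infinitely divisible approximation.** We give one theorem for arbitrary laws and one, in a stronger distance, for laws whose sums have a large atom.

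**2.1. Convex sets.**

**Theorem 1.** *For every law $F$ on $\mathbb R^d$ and every $n\ge1$, there is $D\in\mathscr D$ such that*

$$
\rho_c(F^n,D)\le C_d\,n^{-2/3}. \tag{3}
$$

*Consequently $c\,n^{-2/3}\le\Delta_d(n)\le C_d\,n^{-2/3}$ for all $d$ and $n$.*

This is a theorem for fixed dimension. The constant produced by the proof grows very quickly with $d$, and we make no claim about its true size.

**2.2. Total variation.** Zaitsev (1991) constructed a law whose convolution powers stay away from all infinitely divisible laws in total variation. The next theorem shows that the atoms of those powers must decay faster than any power of $n$.

**Theorem 2.** *Let $F$ be a law on $\mathbb R^d$ and let $A>0$. If $\max_xF^n\{x\}\ge n^{-A}$, there is $D\in\mathscr D$ such that*

$$
\|F^n-D\|\le C_A\,n^{-2/3}.
$$

*The constant does not depend on $d$.*

**2.3. Examples.** The first example includes the maximum coordinate and every norm of $S_n$.

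**Corollary 1.** *Let $Y$ have the law $D$ in Theorem 1. For all convex functions $T:\mathbb R^d\to\mathbb R$ and all real $t$,*

$$
\big|\mathbb P\{T(S_n)\le t\}-\mathbb P\{T(Y)\le t\}\big|\le C_d\,n^{-2/3}.
$$

The second example concerns lattice vectors and needs no aperiodicity condition.

**Corollary 2.** *Suppose $X_1\in\mathbb Z^d$ and $\mathbb P\{\|X_1\|_\infty>n^B\}\le1/(2n)$ for some $B\ge0$. Then $\|F^n-D\|\le C_{d,B}\,n^{-2/3}$ for some $D\in\mathscr D$.*

**3. Comparison theorems.** All comparisons in this section are in total variation.

**3.1. A smoothing component and a moment match.** The following theorem is the main new step.

**Theorem 3.** *Split the coordinates of $X_1$ into $b$ blocks, and let $\ell$ be an integer with $n^{0.95}\le\ell\le n$. Suppose that the law of each block of $S_\ell$ has an atom of mass at least $n^{-A}$. If $n\ge C_{A,b}$, there is a law*

$$
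F_1=(1-q)U+qV,\qquad q\le2n^{-0.7},
$$

*where $U$ and $V$ are probability laws and $U$ is supported on at most $C_{A,b}$ points, such that $\|F^n-F_1^n\|\le1/n$.*

Its proof uses three lemmas. Let $G$ be a finitely generated subgroup of $\mathbb R^d$, with the discrete topology. Its dual group is a torus, and we denote the Haar probability on this torus by $\mathrm{vol}$. Write $t\cdot x\in\mathbb R/2\pi\mathbb Z$ for the pairing and $\langle a\rangle$ for the distance from $a$ to $2\pi\mathbb Z$. For a finitely supported measure $M$ on $G$ of mass at most one, define

$$
|t|_M^2=\iint\langle t\cdot(x-x')\rangle^2\,M(dx)\,M(dx').
$$

Then $|\cdot|_M$ is even and subadditive. Since $\cos a\le1-2\langle a\rangle^2/\pi^2$, the Fourier transform satisfies

$$
|\widehat M(t)|\le\exp(-|t|_M^2/\pi^2). \tag{4}
$$

Put $\varepsilon=n^{-0.05}$. For a finite nonempty set $\mathcal Y\subset G$, let

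$$
\mathcal B(\mathcal Y)=\{t:\langle t\cdot(y-y')\rangle\le\varepsilon\ \text{ for all }y,y'\in\mathcal Y\},
$$

and let $j\mathcal Y$ be the set of sums of $j$ elements of $\mathcal Y$, with repetition allowed. In Lemmas 1–3 we assume $B\ge1$ and $n\ge C_B$. No constant depends on $G$.

**Lemma 1.** *Suppose $M$ has mass between $1/2$ and $1$, and $\mathrm{vol}\{t:|t|_M\le n^{-0.45}\}\ge n^{-B}$. Then some $\mathcal X\subset\operatorname{supp}M$ satisfies*

$$
M(G\setminus\mathcal X)\le n^{-0.75},\qquad \mathrm{vol}\,\mathcal B(\mathcal X)\ge n^{-B}.
$$

**Lemma 2.** *Suppose $\mathrm{vol}\,\mathcal B(\mathcal Y)\ge n^{-B}$, and fix $y_0\in\mathcal Y$. For $t\in\mathcal B(\mathcal Y)$, let $\alpha_t(y)\in[-\varepsilon,\varepsilon]$ represent $t\cdot(y-y_0)$.*

*(i) The functions $\alpha_t$ span a subspace of $\mathbb R^{\mathcal Y}$ of dimension at most $20B$.*

*(ii) For $1\le j\le n$, we have $|j\mathcal Y|\le n^{22B}$.*

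These two lemmas form a weak inverse Littlewood–Offord theorem for measures. Results of this kind go back to Arak, and the arguments follow Halász (1977), Tao and Vu (2009) and Nguyen and Vu (2011). The next lemma extracts the smoothing component. It uses maximal dissociated sets, a device familiar from Chang (2002).

**Lemma 3.** *Let $M$ have finite support $\mathcal X$ and mass greater than $q_1>0$. Suppose $|j\mathcal X|\le n^{22B}$ for $1\le j\le n$. Then $M=q_1W+M'$, where $W$ is a probability law, $M'\ge0$, and*

$$
\langle t\cdot(y-y')\rangle\le C_B(\log n)\,|t|_W
\quad\text{for all }t\text{ and all }y,y'\in\operatorname{supp}M'. \tag{5}
$$

By (4) and (5), a moderate power of $W$ suppresses every frequency outside $\mathcal B(\operatorname{supp}M')$. At the remaining frequencies, Lemma 2(i) shows that boundedly many moments determine $\widehat{M'}$ to high accuracy. Moment matching on the effective support of a Fourier transform was used for Poisson multinomial laws by Diakonikolas, Kane and Stewart (2016).

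**3.2. An aggregate match of three moments.**

**Theorem 4.** *Let $U$ be a law supported on $N+1$ points, each of mass at least $n^{-2/3}$. Then $\|U^n-D_0\|\le C_N\,n^{-2/3}$ for some $D_0\in\mathscr D$.*

The rate $n^{-2/3}$ for binomial and multinomial laws goes back to Meshalkin (1960), and we do not claim it as new. We prove the form needed here. The Lévy measure in our proof has a main part and a correction of mass at most one, supplied by the next lemma.

**Lemma 4.** *There is $c_N>0$ with the following property. Let $\beta\in\mathbb R^N$, and let $Q$ be a real cubic form in $N$ variables. Suppose all coordinates of $\beta$ and all coefficients of $Q$ have absolute value at most $c_N$. Then some nonnegative measure $\gamma$ on $\{-2,-1,0,1,2\}^N$, of mass at most one, satisfies*

$$
\int u\,\gamma(du)=\beta,\qquad \int uu^T\gamma(du)=I,\qquad \frac16\int(w\cdot u)^3\gamma(du)=Q(w).
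$$

**3.3. Adding a rare component.** No condition is placed on the law $V$ below.

**Theorem 5.** *Let $F=(1-q)U+qV$, where $U$ and $V$ are probability laws and $U$ is supported on at most $N$ points. Then $\|F^n-D\|\le C_N(q+n^{-2/3})$ for some $D\in\mathscr D$.*

The exponent $2/3$ reflects a balance between two costs. An atom of mass $p$ can be treated as rare, at cost $p$. Alternatively, its first three moments can be corrected by a bounded number of jumps, at cost $(np)^{-2}$. The two costs agree when $p=n^{-2/3}$.

**4. Anti-concentration near convex boundaries.** To apply Theorem 3 to an arbitrary law, we round the summands. The grid must be coarse enough to create atoms of polynomial size, yet fine enough that convex sets do not detect the rounding. The next lemma selects the coordinates. For $0\le k\le d$, put $h(u)=\max_{i\le k}|u_i|$, with $h=0$ when $k=0$.

**Lemma 5.** *Let $Z$ be a random vector in $\mathbb R^d$, and let $0<\theta<1$. After an invertible linear change of coordinates, there is $k\in\{0,\dots,d\}$ such that*

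$$
\mathbb P\{|Z_i|\le1\}\ge\theta\ \ (i\le k),\qquad \mathbb P\{Z_i=0\}\ge\theta\ \ (i>k), \tag{6}
$$

$$
\mathbb P\{|u\cdot Z|\le h(u)/4\}\le\theta\quad\text{whenever }h(u)>0. \tag{7}
$$

Condition (7) concerns slabs. For a sum of enough independent terms it also controls curved boundaries. Fix an integer $J=J_d$ with $2^J>(J+1)^{2d}$.

**Theorem 6.** *Let $Y_1,\dots,Y_J$ be independent and identically distributed, and suppose $Z=Y_1-Y_2$ satisfies (7). Put $\Xi=[0,1/(4d)]^k\times\{0\}^{d-k}$. For every compact convex set $K$,*

$$
\mathbb P\{Y_1+\dots+Y_J\in(K+\Xi)\cap(K^c+\Xi)\}\le C_d\,\theta^{1/2^J}.
$$

The proof uses decoupling as in Costello, Tao and Vu (2006). Fox, Kwan and Spink (2023) study the related Littlewood–Offord problem for sets in convex position. The small exponent $1/2^J$ causes no difficulty, because Theorem 3 allows $\theta$ to be any fixed negative power of $n$.

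## Supplement

Throughout, $n$ is assumed to exceed a constant depending only on the parameters of the result being proved. For Theorems 1, 2, 4 and 5, smaller $n$ are covered by enlarging the constant in the conclusion.

**A1. Proofs of the results in Section 2.**

**A1.1. Proof of Theorem 1.** Put $\ell=\lfloor n/J\rfloor$ and $\theta=n^{-2^J}$. Let $Z$ be the difference of two independent copies of $S_\ell$. Invertible linear maps preserve convexity and the class $\mathscr D$, so we may use the coordinates of Lemma 5.

Obtain $X_j'$ from $X_j$ by rounding its first $k$ coordinates down to multiples of $1/(4dn)$. Let $F'$ be the law of $X_j'$, and let $S'_m$ denote the partial sums of the rounded vectors. Then $S_n-S_n'\in\Xi$.

Let $K$ be compact and convex. If exactly one of $S_n$ and $S_n'$ belongs to $K$, then $S_n\in(K+\Xi)\cap(K^c+\Xi)$. Group the first $J\ell$ summands into $J$ sums of length $\ell$, and condition on the remaining summands. Theorem 6, applied to a translate of $K$, gives

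$$
|F^n(K)-(F')^n(K)|\le C_d/n.
$$

Every convex Borel set can be approximated from inside, under $F^n+(F')^n$, by compact sets and hence by their convex hulls. Therefore

$$
\rho_c(F^n,(F')^n)\le C_d/n. \tag{8}
$$

Let $Z'$ be the rounded counterpart of $Z$. For $i\le k$, we have $|Z_i'-Z_i|\le1$. By (6), with probability at least $\theta$ the variable $Z_i'$ lies among the $16dn+1$ grid points in $[-2,2]$. For $i>k$, we have $\mathbb P\{Z_i'=0\}\ge\theta$. Thus every $Z_i'$ has an atom of mass at least $n^{-A}$, where $A=2^J+2$. Convolution cannot increase the largest atom, so each coordinate of $S'_\ell$ has such an atom too.

Apply Theorem 3 to $F'$ with $b=d$, and apply Theorem 5 to the resulting law $F_1$. This gives $D\in\mathscr D$ with $\|(F')^n-D\|\le C_dn^{-2/3}$. Together with (8), it proves (3).

For the lower bound, take $F$ supported on the first coordinate axis. A marginal of an infinitely divisible law is infinitely divisible. Hence $\Delta_d(n)\ge\Delta_1(n)$, and (2) applies. $\square$

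**A1.2. Proofs of Theorem 2 and the corollaries.** Theorem 2 follows from Theorem 3 with $b=1$ and $\ell=n$, followed by Theorem 5.

Corollary 1 holds because $\{T\le t\}$ is closed and convex.

In Corollary 2, we have $\|S_n\|_\infty\le n^{B+1}$ with probability at least $1/2$. Thus $F^n$ has an atom of mass at least $\frac12(2n^{B+1}+1)^{-d}$, which is at least $n^{-d(B+2)}$ for $n\ge6$. Theorem 2 applies. $\square$

**A2. Proofs of the results in Section 3.**

**A2.1. Proof of Lemma 1.** Put $\eta=n^{-0.45}$ and $\Theta_j=\{t:|t|_M\le j\eta\}$. The volumes of these sets lie between $n^{-B}$ and $1$. Hence some integer $1\le j\le1+3B\log n$ satisfies

$$
\mathrm{vol}\,\Theta_{j+1}\le\tfrac32\,\mathrm{vol}\,\Theta_j.
$$

For $v\in G$, define

$$
\phi(v)^2=\frac1{\mathrm{vol}\,\Theta_j}\int_{\Theta_j}\langle t\cdot v\rangle^2\,dt.
$$

Let $s\in\Theta_1$. Both $\Theta_j$ and $\Theta_j-s$ lie in $\Theta_{j+1}$, so their intersection has volume at least $\frac12\mathrm{vol}\,\Theta_j$. Averaging the inequality $\langle s\cdot v\rangle\le\langle t\cdot v\rangle+\langle(t+s)\cdot v\rangle$ over this intersection gives

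$$
\langle s\cdot v\rangle\le4\phi(v). \tag{9}
$$

By Fubini's theorem, $\iint\phi(x-x')^2M(dx)M(dx')\le j^2\eta^2$. Choose $x_*$ with $\int\phi(x-x_*)^2M(dx)\le2j^2\eta^2$, and set

$$
\mathcal X=\{x\in\operatorname{supp}M:\phi(x-x_*)\le\varepsilon/8\}.
$$

Markov's inequality gives $M(G\setminus\mathcal X)\le128j^2n^{-0.8}\le n^{-0.75}$. By (9), $\Theta_1\subset\mathcal B(\mathcal X)$. $\square$

**A2.2. Proof of Lemma 2.** Write $\mathcal B=\mathcal B(\mathcal Y)$, and give $\mathbb R^{\mathcal Y}$ the supremum norm.

(i) Suppose that $\alpha_{t_1},\dots,\alpha_{t_r}$ are linearly independent, where $r=\lfloor20B\rfloor+1$. By a comparison of volumes, the ball of radius $1/2$ in their span contains at least $\{2(r+2)\varepsilon\}^{-r}$ points at mutual distances greater than $(r+2)\varepsilon$.

Round the coefficients of each such point to integers. This moves it by at most $r\varepsilon/2$. We obtain equally many functions $f=\sum_i c_i\alpha_{t_i}$ with $c_i\in\mathbb Z$, of norm at most one and at mutual distances greater than $2\varepsilon$.

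Associate with $f$ the character $s=\sum_i c_it_i$. Then $s\cdot(y-y_0)=f(y)$ modulo $2\pi$. The corresponding translates $s+\mathcal B$ are disjoint. Indeed, an intersection would imply $\langle f(y)-f'(y)\rangle\le2\varepsilon$ for all $y$. Since $|f-f'|\le2<\pi$, this would give $\|f-f'\|_\infty\le2\varepsilon$. Consequently

$$
\{2(r+2)\}^{-r}\,n^{r/20-B}\le1,
$$

which is false for large $n$.

(ii) By (i), the functions $\alpha_t$ can be covered by at most $(5n)^{20B}$ balls of radius $1/(2n)$. The preimage of one ball has volume at least $n^{-B}(5n)^{-20B}$. Subtract one of its elements from this preimage to obtain a set $\mathcal B'$ of the same volume, on which $\langle t\cdot(y-y_0)\rangle\le1/n$ for all $y\in\mathcal Y$.

For $t\in\mathcal B'$ and $x\in j\mathcal Y$, we have $\langle t\cdot(x-jy_0)\rangle\le1$. Since $\cos1>1/2$, Parseval's identity yields

$$
|j\mathcal Y|=\int\Big|\sum_{x\in j\mathcal Y}e^{it\cdot x}\Big|^2dt\ \ge\ \tfrac14|j\mathcal Y|^2\,\mathrm{vol}\,\mathcal B'.
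$$

Thus $|j\mathcal Y|\le4n^B(5n)^{20B}\le n^{22B}$. $\square$

**A2.3. Proof of Lemma 3.** Call $\Lambda\subset\mathcal X$ *dissociated* if distinct subsets of $\Lambda$ with equal cardinality have distinct sums. If such a set has at least $2j$ elements, where $j\le n$, then

$$
2^j\le\binom{2j}{j}\le|j\mathcal X|\le n^{22B}.
$$

So every dissociated set has at most $L=C_B\log n$ elements.

Let $\Lambda$ be a maximal dissociated subset of a nonempty set $\mathcal X'\subset\mathcal X$. Every $y\in\mathcal X'$ has a representation

$$
y=\sum_{z\in\Lambda}c_zz,\qquad c_z\in\{-1,0,1\},\qquad\sum_{z\in\Lambda}c_z=1. \tag{10}
$$

This is clear for $y\in\Lambda$. Otherwise $\Lambda\cup\{y\}$ has two disjoint nonempty subsets with equal cardinalities and equal sums. One of them contains $y$, and solving for $y$ gives (10).

Now remove mass from $M$ in rounds. In each round, choose a maximal dissociated subset of the current support. Remove mass at equal rates from its points until one point is exhausted or the total mass removed reaches $q_1$. The procedure ends after finitely many rounds. Write $q_1W$ for the removed measure and $M'$ for the remainder.

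The law $W$ is a mixture of uniform laws on the chosen sets $\Lambda$. Every $y\in\operatorname{supp}M'$ has the representation (10) for each of them. For any $x'\in G$, it follows that

$$
\langle t\cdot(y-x')\rangle\le\sum_{z\in\Lambda}\langle t\cdot(z-x')\rangle.
$$

Averaging over the mixture bounds the left side by $L\int\langle t\cdot(z-x')\rangle W(dz)$. Apply this to $y$ and $y'$, and integrate $x'$ against $W$. The Cauchy–Schwarz inequality gives $\langle t\cdot(y-y')\rangle\le2L|t|_W$. $\square$

**A2.4. Proof of Theorem 3.**

*Step 1: A large set of frequencies.* Let $\mu_i$ be the law of the $i$th block of $X_1$. The atoms of $\mu_i^\ell$ arise only from the atomic part of $\mu_i$. By monotone convergence, there is a finite set $E_i$ such that the restriction $M_i$ of $\mu_i$ to $E_i$ satisfies

$$
\max_xM_i^\ell\{x\}\ge n^{-A}/2.
$$

In particular $\mu_i(E_i)^\ell\ge n^{-A}/2$, so $1-\mu_i(E_i)\le\ell^{-1}\log(2n^A)$. The restriction $M$ of $F$ to $\prod_iE_i$ therefore has mass at least $1-n^{-0.9}$.

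Let $G_i$ be the group generated by $E_i$, and let $G=\prod_iG_i$. Fourier inversion on $G_i$ and (4) give

$$
\frac{n^{-A}}2\le\int|\widehat M_i|^\ell\le
\mathrm{vol}\{t_i:|t_i|_{M_i}\le n^{-0.45}/b\}+\exp\Big(-\frac{n^{0.05}}{\pi^2b^2}\Big).
$$

The $i$th marginal of $M$ is at most $M_i$, so $|t|_M\le\sum_i|t_i|_{M_i}$. Taking a product of the sets above, we obtain

$$
\mathrm{vol}\{t:|t|_M\le n^{-0.45}\}\ge(n^{-A}/4)^b\ge n^{-B},\qquad B=b(A+1).
$$

*Step 2: The mixture.* Lemma 1 gives a finite set $\mathcal X$ with $F(\mathcal X)\ge1-n^{-0.7}$ and $\mathrm{vol}\,\mathcal B(\mathcal X)\ge n^{-B}$. By Lemma 2(ii), we may apply Lemma 3 to the restriction of $F$ to $\mathcal X$, with $q_1=n^{-0.7}$. Hence

$$
F=q_0V_0+q_1W+(1-q_0-q_1)U_0,\qquad q_0\le n^{-0.7}.
$$

Here $V_0$, $W$ and $U_0$ are probability laws, the last two are supported in $\mathcal X$, and (5) holds on $\mathcal Y=\operatorname{supp}U_0$.

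*Step 3: The moment match.* Since $\mathcal B(\mathcal Y)\supset\mathcal B(\mathcal X)$, Lemma 2(i) applies to $\mathcal Y$. Choose a basis $f_1,\dots,f_r$ of the span of the $\alpha_t$, where $r\le20B$. Put $\kappa=\lceil20(22B+3)\rceil$.

By Carathéodory's theorem, some law $U$ on at most $\binom{r+\kappa}{r}$ points of $\mathcal Y$ gives the same integral as $U_0$ to every polynomial of degree at most $\kappa$ in $f_1,\dots,f_r$. For $t\in\mathcal B(\mathcal Y)$, Taylor expansion of $e^{i\alpha_t}$ now gives

$$
|\widehat U_0(t)-\widehat U(t)|\le2\varepsilon^{\kappa+1}\le2n^{-22B-3}.
$$

Put $m=\lceil n^{0.3}/2\rceil$. For $t\notin\mathcal B(\mathcal Y)$, inequalities (4) and (5) give

$$
|\widehat W(t)|^m\le\exp(-c_Bn^{0.2}/\log^2n)\le n^{-22B-3}.
$$

By Fourier inversion, every point mass of $W^m(U_0-U)$ has absolute value at most $2n^{-22B-3}$. This signed measure is supported on $(m+1)\mathcal X$, so Lemma 2(ii) yields

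$$
\|W^m(U_0-U)\|\le2n^{-3}. \tag{11}
$$

*Step 4: Replacement.* Define $F_1=q_0V_0+q_1W+(1-q_0-q_1)U$, which has the required form. Lindeberg's telescoping identity reads

$$
F^n-F_1^n=(1-q_0-q_1)\sum_{j=0}^{n-1}F^jF_1^{n-1-j}(U_0-U).
$$

Expand $F^jF_1^{n-1-j}$ as a mixture of convolutions of its components. The number of factors equal to $W$ is binomial with parameters $n-1$ and $q_1$. By Chernoff's inequality, it is smaller than $m$ with probability at most $e^{-cn^{0.3}}$. Therefore (11) gives

$$
\|F^n-F_1^n\|\le n\big(2n^{-3}+2e^{-cn^{0.3}}\big)\le1/n.\qquad\square
$$

**A2.5. Proof of Lemma 4.** Let $\gamma_0$ be one half of the uniform probability on the grid. Its second moment matrix is $I$, and its moments of orders one and three vanish.

The monomials of degrees one, two and three are linearly independent on this grid. Thus the linear map from signed measures to these moments is onto, and it has a linear right inverse. Every sufficiently small change in the moments can therefore be produced by changing each weight of $\gamma_0$ by less than that weight. $\square$

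**A2.6. Proof of Theorem 4.** The case $N=0$ is trivial. Label the atoms $x_0,\dots,x_N$ so that their masses satisfy $p_0\ge\dots\ge p_N\ge n^{-2/3}$. The affine map $y\mapsto nx_0+\sum_{i\ge1}y_i(x_i-x_0)$ preserves the form of laws in $\mathscr D$ and does not increase total variation. We may therefore assume that

$$
U=\sum_{i=0}^Np_i\delta_{e_i}\quad\text{on }\mathbb Z^N,
$$

where $e_0=0$ and $e_1,\dots,e_N$ is the standard basis. Put $p=(p_1,\dots,p_N)$ and $\sigma_i=\sqrt{np_i}$, so that $n^{1/6}\le\sigma_i\le n^{1/2}$. All constants in this proof depend only on $N$.

*Step 1: The main part of the Lévy measure.* For $z\in\mathbb C^N$, put

$$
s=\max_{1\le i\le N}\sigma_i|z_i|,\qquad a_i=z\cdot(e_i-p),\qquad g(x)=e^x-1-x.
$$

Then $\sum_{i=0}^Np_ia_i=0$, and $|a_i|\le(N+1)s/\sigma_i$ for $0\le i\le N$. Let $\psi=\sum_{i=0}^Np_ig(a_i)$. For $s\le n^{1/12}$ we have $|\psi|\le Cs^2/n$, and hence

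$$
\Phi_1(z):=\int e^{z\cdot(y-np)}U^n(dy)=(1+\psi)^n=\exp\{n\psi+O(s^4/n)\}. \tag{12}
$$

Let the jumps lead from more frequent atoms to less frequent ones:

$$
\nu_0=n\sum_{0\le j<i\le N}p_ip_j\,\delta_{e_i-e_j}.
$$

The difference $\Gamma(z)=n\psi-\int g(z\cdot v)\nu_0(dv)$ equals

$$
n\sum_{j<i}p_ip_j\{g(a_i)+g(a_j)-g(a_i-a_j)\}+n\sum_ip_i^2g(a_i).
$$

Its quadratic part is $\frac n2(\sum_ip_ia_i)^2=0$.

For $r\ge3$ and $j<i$, every monomial of $a_i^r+a_j^r-(a_i-a_j)^r$ contains $a_j$. Since $\sigma_j\ge\sigma_i$, this expression has absolute value at most $(Cs)^r\sigma_i^{1-r}\sigma_j^{-1}$. Moreover, for $j\le i$,

$$
np_ip_j\,\sigma_i^{1-r}\sigma_j^{-1}=\sigma_i^{3-r}\sigma_j/n\le n^{-r/6}.
$$

The homogeneous part of $\Gamma$ of degree $r\ge3$ is thus bounded by $(Csn^{-1/6})^r/r!$. Let $P$ be its cubic part, which has real coefficients. Then

$$
|P(z)|\le Cs^3n^{-1/2}\ \ \text{for all }z,\qquad
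\Gamma(z)=P(z)+O(s^4n^{-2/3})\ \ \text{for }s\le n^{1/12}. \tag{13}
$$

*Step 2: The correction.* Let $R\ge1$ be a constant to be chosen. For $1\le i\le N$, put

$$
m_i=\lceil R\sigma_in^{-1/6}\rceil,\qquad w_i=m_iz_i.
$$

Then $m_i\ge R$ and $Rsn^{-1/6}\le\max_i|w_i|\le2Rsn^{-1/6}$. Define

$$
\nu_1=\nu_0-\sum_{i=1}^Nm_i^2\delta_{e_i}.
$$

We have $\nu_0\{e_i\}=np_0p_i\ge\sigma_i^2/(N+1)$ and $m_i^2\le4R^2\sigma_i^2n^{-1/3}$. For large $n$, it follows that $\nu_1\ge0$ and $\nu_1\{e_i\}\ge\sigma_i^2/(2N+2)$.

Write

$$
np-\int v\,\nu_1(dv)=a_*+\vartheta,\qquad a_*\in\mathbb Z^N,\quad\vartheta\in[0,1)^N,
$$

and set

$$
\beta_i=\vartheta_i/m_i,\qquad Q(w)=P(z)+\sum_{i=1}^N\frac{w_i^3}{6m_i}.
$$

By (13) and Cauchy's estimates, the coefficients of $P$ as a polynomial in $w$ are at most $C/R^3$ in absolute value, with $C$ independent of $R$. We can therefore fix $R=R_N$ so that Lemma 4 applies to $\beta$ and $Q$.

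Let $\gamma'$ be the image of the resulting measure $\gamma$ under $u\mapsto(m_iu_i)_{i\le N}$. Put

$$
\nu=\nu_1+\gamma',\qquad D_0=\delta_{a_*}\mathrm{CP}(\nu).
$$

The law $D_0$ is supported on $\mathbb Z^N$ and has mean $np$. For $s\le n^{1/12}$, the moment identities of Lemma 4 give

$$
\int g(w\cdot u)\gamma(du)-\sum_{i=1}^Nm_i^2g(z_i)=P(z)+O(s^4n^{-2/3}).
$$

Combining this with (13), we obtain in the same range

$$
\Phi_2(z):=\int e^{z\cdot(y-np)}D_0(dy)=\exp\Big\{\int g(z\cdot v)\nu(dv)\Big\}
=\exp\{n\psi+O(s^4n^{-2/3})\}. \tag{14}
$$

*Step 3: Inversion.* Let $z=\zeta+\mathrm it$, where $\zeta_i=\pm1/\sigma_i$ and $t\in[-\pi,\pi]^N$. Then $1\le s\le1+\max_i\sigma_i|t_i|$. By (12) and (14), both $\Phi_1(\zeta)$ and $\Phi_2(\zeta)$ are bounded by $C$. Also,

$$
|\Phi_2(z)|=\Phi_2(\zeta)\exp\Big\{-\int e^{\zeta\cdot v}(1-\cos(t\cdot v))\nu(dv)\Big\}.
$$

The exponential tilt of $U$ by $\zeta$ has masses $p_i'\ge e^{-2}p_i$, and

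$$
|\Phi_1(z)|\le\Phi_1(\zeta)\Big\{1-2\sum_{i=1}^Np_0'p_i'(1-\cos t_i)\Big\}^{n/2}.
$$

The lower bounds on $p_0$ and $\nu\{e_i\}$ show that both transforms are at most $C\exp(-c\sum_i\sigma_i^2t_i^2)$ in absolute value.

When $s\le n^{1/12}$, use (12) and (14) to bound their difference. When $s>n^{1/12}$, use $1\le s^8n^{-2/3}$. In both cases,

$$
|\Phi_1(z)-\Phi_2(z)|\le Cn^{-2/3}s^8\exp\Big(-c\sum_i\sigma_i^2t_i^2\Big).
$$

For $y\in\mathbb Z^N$, choose the sign of $\zeta_i$ to agree with that of $y_i-np_i$. Fourier inversion gives

$$
|U^n\{y\}-D_0\{y\}|\le Cn^{-2/3}\prod_{i=1}^N\sigma_i^{-1}e^{-|y_i-np_i|/\sigma_i}.
$$

Summing over $y$ completes the proof. $\square$

**A2.7. Proof of Theorem 5.** Move all atoms of $U$ with mass less than $n^{-2/3}$ into $V$. This increases $q$ by at most $Nn^{-2/3}$. After renormalization, Theorem 4 applies to $U=\sum_ip_i\delta_{x_i}$ and gives a law $D_0$. Define

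$$
D=D_0\,\mathrm{CP}(nq\,V\widetilde U)\in\mathscr D.
$$

We first show that

$$
\|U^n\widetilde U^k-U^{n-k}\|\le8Nk/n,\qquad0\le k\le n. \tag{15}
$$

Fix $i\ne j$, and put $v=x_i-x_j$ and $p_*=\min(p_i,p_j)$. The law $U$ contains the uniform law $H$ on $\{x_i,x_j\}$ as a mixture component of weight $2p_*$. By unimodality of the binomial law, $\|H^l(\delta_v-\delta_0)\|\le2/\sqrt{l+1}$.

If $l$ is binomial with parameters $m$ and $2p_*$, then $\mathbb E(l+1)^{-1}\le\{2p_*(m+1)\}^{-1}$. Taking $m=\lfloor n/4\rfloor$, we obtain

$$
\|U^{2m}(\delta_v-\delta_0)^2\|\le\|U^m(\delta_v-\delta_0)\|^2\le\frac8{np_*}.
$$

Moreover,

$$
U\widetilde U-\delta_0=\sum_{i<j}p_ip_j\,\delta_{x_j-x_i}(\delta_{x_i-x_j}-\delta_0)^2.
$$

It follows that $\|U^{n-k}(U\widetilde U-\delta_0)\|\le8N/n$ for $k\le n/2$. Telescoping $(U\widetilde U)^k-\delta_0$ proves (15) in this range. For $k>n/2$, the bound is trivial.

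Let $b_k$ and $\pi_k$ be the probabilities of the binomial$(n,q)$ and Poisson$(nq)$ laws. The bound of Barbour and Hall (1984) gives $\sum_k|b_k-\pi_k|\le2q$. Since

$$
F^n=\sum_{k\le n}b_kV^kU^{n-k},\qquad D=\sum_{k\ge0}\pi_kV^kD_0\widetilde U^k,
$$

inequality (15) and Theorem 4 yield

$$
\|F^n-D\|\le2q+\|U^n-D_0\|+\sum_{k\le n}b_k\frac{8Nk}n\le(2+8N)q+C_Nn^{-2/3}.\qquad\square
$$

**A3. Proofs of the results in Section 4.**

**A3.1. Proof of Lemma 5.** For $u\in\mathbb R^d$, define

$$
\tau(u)=\min\{r\ge0:\mathbb P\{|u\cdot Z|\le r\}\ge\theta\}.
$$

This function is absolutely homogeneous. Let $H_0$ be the span of $\{u:\tau(u)=0\}$, and let $k=d-\dim H_0$.

We claim that $\tau(u)\ge c\operatorname{dist}(u,H_0)$ for some $c>0$, which may depend on $Z$ and $\theta$. Otherwise there are vectors $v_j$ with $\operatorname{dist}(v_j,H_0)=1$ and $\tau(v_j)\to0$. Pass to a subsequence for which the subspace $H=\{x:v_j\cdot x\to0\}$ has the largest possible dimension. By maximality, $\liminf_j|v_j\cdot x|>0$ for every $x\notin H$. Hence

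$$
\mathbb P\{Z\in H\}\ge\mathbb P\{|v_j\cdot Z|\le\tau(v_j)\text{ infinitely often}\}\ge\theta.
$$

Thus $H^\perp\subset H_0$. But the projection of $v_j$ onto $H$ tends to zero, so $\operatorname{dist}(v_j,H^\perp)\to0$. This contradiction proves the claim.

Choose a basis $u^{(k+1)},\dots,u^{(d)}$ of $H_0$ on which $\tau$ vanishes. If $k=0$, this basis proves the lemma. Otherwise the claim shows that

$$
\frac{|\det(u^{(1)},\dots,u^{(d)})|}{\prod_{i\le k}\tau(u^{(i)})},\qquad u^{(1)},\dots,u^{(k)}\notin H_0,
$$

has a finite positive supremum. Choose vectors attaining at least half of it, and scale them so that $\tau(u^{(i)})=1$ for $i\le k$. In the coordinates $x\mapsto(u^{(i)}\cdot x)_{i\le d}$, property (6) holds.

Let $u=\sum_ic_iu^{(i)}\notin H_0$. For $i\le k$, replacing $u^{(i)}$ by $u$ multiplies the displayed ratio by $|c_i|/\tau(u)$. Therefore $\tau(u)\ge\frac12\max_{i\le k}|c_i|$, which implies (7). $\square$

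**A3.2. Proof of Theorem 6.** Put $T=(K+\Xi)\cap(K^c+\Xi)$. This set is empty when $k=0$, so assume $k\ge1$. For $\xi,\xi'\in\Xi$,

$$
|u\cdot(\xi-\xi')|\le h(u)/4. \tag{16}
$$

*Step 1: Decoupling.* Take independent copies $Y_l^0,Y_l^1$ of each $Y_l$. Put

$$
v_l=Y_l^1-Y_l^0,\qquad x_\omega=\sum_lY_l^{\omega_l}\quad(\omega\in\{0,1\}^J).
$$

The $v_l$ are independent copies of $Z$. Applying the Cauchy–Schwarz inequality once for each index $l$ gives

$$
\mathbb P\{Y_1+\dots+Y_J\in T\}^{2^J}\le\mathbb P\{x_\omega\in T\text{ for all }\omega\}. \tag{17}
$$

Let $E$ be the event that some $u$ with $h(u)>0$ satisfies $|u\cdot v_l|\le h(u)/4$ for at least $d$ indices $l$.

*Step 2: The event on the right of (17) is contained in $E$.* Suppose that every $x_\omega$ lies in $T$, and fix $\omega$. There are $\xi,\xi'\in\Xi$ with $x_\omega-\xi\notin K$ and $x_\omega-\xi'\in K$. Strict separation gives a vector $u$ with

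$$
u\cdot(x_\omega-\xi)>\max_{y\in K}u\cdot y.
$$

Then $u\cdot(\xi'-\xi)>0$, so $h(u)>0$. Every $x_{\omega'}$ lies in $K+\Xi$, so (16) gives $u\cdot(x_{\omega'}-x_\omega)<h(u)/4$.

Let $\omega'$ differ from $\omega$ only at $l$. The last inequality shows that

$$
\omega_l=\mathbf 1\{u\cdot v_l>0\}\quad\text{whenever }|u\cdot v_l|>h(u)/4.
$$

If $E$ fails, every $\omega$ therefore lies within Hamming distance $d-1$ of a pattern $(\mathbf 1\{u\cdot v_l>0\})_{l\le J}$. By the Sauer–Shelah lemma, there are at most $(J+1)^d$ such patterns. Each has at most $(J+1)^d$ vectors within that distance. This gives $2^J\le(J+1)^{2d}$, contrary to the choice of $J$.

*Step 3: The probability of $E$.* On $E$, rescale $u$ and change its sign if necessary. For some $i\le k$ and some set $I$ of $d$ indices, the polyhedron

$$
\{u:\ u_i=1,\ \ |u_j|\le1\ (j\le k),\ \ |u\cdot v_l|\le1/4\ (l\in I)\}
$$

is then nonempty. A minimal nonempty face of it is an affine subspace, defined by $u_i=1$ and by at most $d-1$ of the inequalities taken as equalities. Some $l\in I$ occurs in none of these equalities.

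Let $u^*$ be the point of least norm in this affine subspace. It satisfies $h(u^*)=1$ and $|u^*\cdot v_l|\le1/4$.

For each fixed choice of $i$, $I$, $l$ and the equalities, the least-norm solution, when it exists, is a Borel function of $(v_{l'})_{l'\ne l}$. It is therefore independent of $v_l$. By (7), the probability that it exists and has both properties is at most $\theta$. The number of choices depends only on $d$, so $\mathbb P(E)\le C_d\theta$. Inequality (17) completes the proof. $\square$
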